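\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Generic unique continuation, solvability, and Runge approximation]{Generic unique continuation across characteristic surfaces, solvability, and Runge approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

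\begin{document}

\begin{abstract}
Zero solutions which vanish on one side of a characteristic surface obstruct global solvability and Runge approximation for non-elliptic equations. We show that this obstruction is unstable unless the equation is of hyperbolic nature. For an arbitrary operator $P$ with smooth coefficients and a Baire generic smooth potential $V$, solutions of $(P+V)u=0$ continue uniquely across every hypersurface, characteristic or not, in whose normal direction the principal symbol has a simple non-real root.

As a consequence, the main theorems of the elliptic theory extend to operators of principal type which have such a root in every direction. For generic $V$, the operator $P+V$ is surjective on the smooth functions on every open set, and the Lax--Malgrange description of Runge pairs holds, both for smooth functions and for Whitney jets.

For constant nonsingular principal parts, with exceptions only in order two and in dimension four, we determine all open sets on which $P+V$ is surjective for some, or equivalently for generic, $V$. The condition is a minimum principle for the boundary distance on the propagation cones. It is void exactly when the principal part is not hyperbolic.
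\end{abstract}

\maketitle

\section{Introduction}

On which open sets can a linear partial differential equation be solved for every smooth right hand side? Malgrange \cite{Mal} reduced this question, for constant coefficients, to $P$-convexity for supports, and there is a similar reduction for operators of real principal type \cite{DH}. Turning the condition into geometry has proved difficult. Every open set is $P$-convex for supports if and only if $P(D)$ is elliptic \cite[Corollary 10.8.2]{H2}. Geometric descriptions are known in the plane \cite[Theorem 10.8.3]{H2}, for the wave operator \cite{Pe81}, and, under hypotheses on the boundary, for constant coefficient operators of real principal type \cite{Pe79,Ti}. Cia\'s and Kalmes \cite{CK} recently obtained one for a class of operators whose characteristic cone is a linear subspace.

The situation for approximation is similar. For elliptic operators with unique continuation, the theorem of Lax \cite{Lax56} and Malgrange \cite{Mal} says that solutions on $X_1$ are limits of solutions on $X_2\supset X_1$ precisely when $X_2\setminus X_1$ has no compact component. There are Runge theorems for parabolic operators \cite{EGP} and for certain operators with a linear characteristic cone \cite{Ka,CK}, under stronger geometric conditions. In both problems the difficulty comes from zero solutions which vanish on one side of a characteristic surface. Such solutions exist for every non-elliptic operator with constant coefficients \cite[Theorem 8.6.7]{H1}, and at simply characteristic analytic surfaces for operators with analytic coefficients \cite[Theorem 5.2.1]{H0}. For smooth coefficients they have been constructed after a perturbation of the operator \cite{AB79}.

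The aim of this article is to show that a generic term of order zero destroys these solutions, except in directions of hyperbolic type, and to use this to attack both problems. The basic result is Theorem \ref{th:main} in Section \ref{sec:zero}. Let $P$ be any operator with smooth coefficients and principal symbol $p$. For all $V$ in a residual set of smooth functions, the support of a solution of $(P+V)u=0$ has no normal $N$ for which $\tau\mapsto p(x,\xi+\tau N)$ has a simple non-real zero for some real $\xi$. Calder\'on's theorem \cite{Ca} needs a non-characteristic surface and conditions on all roots. Here one root suffices, no convexity is required, and the surface may be characteristic everywhere. For instance, $\partial_1\Delta+V$ has the unique continuation property for generic $V$. We know of no earlier example of a non-elliptic operator of real principal type with this property.

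Section \ref{sec:surj} treats solvability. If $P$ is of principal type and has a simple non-real root in every direction, then $P+V$ is generically surjective on every open set (Theorem \ref{th:every}). Theorem \ref{th:char} characterizes geometrically, in any dimension and with no assumption on the boundary, the open sets on which $P+V$ is generically surjective when the principal part has constant coefficients and is nonsingular. Apart from cubics in four variables, it covers all principal parts of order at least three outside a proper algebraic subset. In Section \ref{sec:runge} we prove the Lax--Malgrange theorem for the operators of Theorem \ref{th:every}. An appendix contains a lemma on polynomials.

The proof of Theorem \ref{th:main} uses a technique invented for the opposite purpose. We glue approximate solutions across thin layers and absorb the error in a potential, as in the counterexamples to uniqueness of Cohen, Pli\'s and H\"ormander \cite[Section 13.6]{H2}, Alinhac \cite{Al}, and Alinhac and Baouendi \cite{AB95}. Applied to the transposed operator, this yields uniqueness. The role of a non-real root is that of Lax's work on ill-posed Cauchy problems \cite{Lax57}. Baire's theorem was used to exclude solutions of non-solvable equations by Lewy \cite{Le} and by Jacobowitz and Tr\`eves \cite{JT}. The cone condition in Theorem \ref{th:char} is modelled on Persson's work on the wave operator \cite{Pe81}.

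Our potentials are complex valued, and genericity cannot be dropped (Remark \ref{rem:dense}). In particular, we do not characterize $P$-convexity for the unperturbed operator $P(D)$. We do not treat Runge pairs for hyperbolic operators. Our notation for distributions and wave front sets is that of \cite{H1}.

\section{Supports of zero solutions for generic potentials}\label{sec:zero}

Let $M\subset\R^d$ be open, and let $\E(M)$ be the Fr\'echet space of complex valued smooth functions on $M$. An \emph{operator on $M$} is an expression $P=\sum_{|\alpha|\le m}a_\alpha(x)D^\alpha$ with $m\ge1$, $a_\alpha\in\E(M)$ and $D=-i\partial$. Its principal symbol is $p(x,\xi)=\sum_{|\alpha|=m}a_\alpha(x)\xi^\alpha$. Its transpose $P^t$ has principal symbol $(-1)^mp$. A statement holds for \emph{generic} $V$ if it holds on a residual subset of $\E(M)$, that is, on a set containing a countable intersection of dense open sets. We write $B(x,R)$ for open balls and $\|g\|_{n,A}=\sup\{|\partial^\alpha g(x)|\colon x\in A,\ |\alpha|\le n\}$.

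\begin{definition}
(i) Let $F$ be a relatively closed subset of an open set. A vector $N\neq0$ is an \emph{exterior normal} of $F$ at $x\in F$ if $B(x+tN,t|N|)\cap F=\emptyset$ for small $t>0$ (cf.\ \cite[Section 8.5]{H1}).

(ii) A vector $N\in\R^d\setminus\{0\}$ is a \emph{non-hyperbolic direction} for $P$ at $x$ if, for some $\xi\in\R^d$, the polynomial $\tau\mapsto p(x,\xi+\tau N)$ has a simple non-real zero. We allow $p(x,N)=0$. The operator is \emph{totally non-hyperbolic} if every $N\neq0$ is non-hyperbolic at every $x\in M$.
\end{definition}

The non-hyperbolic directions of $P$ and $P^t$ agree, and they are invariant under multiplication by non-zero real numbers. The next lemma is the heart of the paper. It says that a small change of the potential makes an ill-posed Cauchy problem approximately solvable.

\begin{lemma}\label{lem:layers}
Let $s$ be a smooth real function near $x_0\in M$ such that $s(x_0)=0$ and $ds(x_0)$ is a non-hyperbolic direction for $p$ at $x_0$. Then $x_0$ has arbitrarily small open neighborhoods $U\Subset M$ with the following property. Let $L$ be any operator on $M$ with principal symbol $p$, and let $\delta<\delta'$, $f\in\D(U\cap\{s<\delta\})$, $n\in\N$ and $\epsilon>0$. Then there are $w\in\E(U)$ and $r\in C^n(U)$ with
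\[
(L+r)w=f\text{ in }U,\qquad \|r\|_{n,U}<\epsilon,\qquad \|w\|_{n,U\cap\{s>\delta'\}}<\epsilon .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the phase.} Choose coordinates $x=(y,s)$ with $x_0=0$ and dual variables $(\eta,\tau)$, and put $N=(0,1)$. By homogeneity there is a real $\xi_0$ such that $\zeta_0=\xi_0+iN=(\eta_0,\tau_0)$ satisfies $p(0,\zeta_0)=0$ and $\partial_\tau p(0,\zeta_0)\ne0$. Euler's identity gives $\eta_0\neq0$. Let $\tau(x,\eta)$ be the smooth root of $p(x,\eta,\cdot)$ with $\tau(0,\eta_0)=\tau_0$. It is homogeneous of degree one in $\eta$, so $\langle\eta_0,\partial_\eta\im\tau(0,\eta_0)\rangle=1$. Hence the real first order equation
\[
\im\tau(y,\sigma,\partial_y\psi)=1,
\]
in which $\sigma$ is a parameter, has a smooth real solution $\psi(y,\sigma)$ near the origin with $\partial_y\psi(0,0)=\eta_0$.

There is a smooth function $\varphi_0(x,\sigma)$ such that $\varphi_0=\psi$ and $\partial_s\varphi_0=\tau(x,\partial_y\psi)$ on $\{s=\sigma\}$, and $p(x,\partial_x\varphi_0)$ vanishes to infinite order there. Indeed, since the root is simple, these requirements determine the Taylor series of $\varphi_0$ in $s-\sigma$ recursively, and Borel's theorem applies. Note that $\im\varphi_0=s-\sigma+O((s-\sigma)^2)$. For $K>0$ put
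\[
\Phi(s)=\frac{e^{-K\delta}-e^{-Ks}}{K},\qquad \varphi(x,\sigma)=e^{-K\sigma}\varphi_0(x,\sigma)+i\Phi(\sigma).
\]
Then $p(x,\partial_x\varphi)$ also vanishes to infinite order on $\{s=\sigma\}$, and Taylor's formula gives
\begin{equation}\label{eq:envelope}
\im\varphi(x,\sigma)=\Phi(s)+q(x,\sigma)(s-\sigma)^2
\end{equation}
with a smooth function $q$. As $K\to\infty$,
\[
q(0,0)=K/2+O(1),\qquad \partial_x\partial_\sigma\varphi(0,0)=-K\zeta_0+O(1).
\]
The polynomial $\tau\mapsto p(0,\xi_0+\tau N)$ is not zero, so we can fix $\beta\in\R$ with $p(0,\xi_0-\beta N)\neq0$. The real covector
\[
\nu(x,\sigma)=\partial_x(\re\partial_\sigma\varphi-\beta\im\partial_\sigma\varphi)
\]
equals $-K(\xi_0-\beta N)+O(1)$ at the origin. We fix $K$ so large that $q>0$ and $p(x,\nu)\ne0$ at the origin. Then we take $U=\{|y|<r_0,\ |s|<r_0\}$, with $r_0$ so small that these inequalities and $\partial_\tau p(x,\partial_x\varphi)\ne0$ hold for $x\in\overline U$ and $|\sigma|\le2r_0$. These choices do not depend on $\delta$ or on the lower order terms of $L$.

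\emph{Step 2: the layers.} The transport equations for $L$ and $\varphi$ contain $\partial_s$ with a non-vanishing coefficient. So they can be solved to infinite order on $\{s=\sigma\}$, with $a_0=1$ and $a_l=0$, $l\geq1$, on that set. Let $a(x,\sigma,\lambda)\sim\sum_l\lambda^{-l}a_l(x,\sigma)$ be an asymptotic sum with $a=1$ on $\{s=\sigma\}$. For large $\lambda$ put
\[
h=\lambda^{-1/3},\qquad\sigma_k=kh,\qquad w_k=e^{i\lambda\varphi(\cdot,\sigma_k)}a(\cdot,\sigma_k,\lambda).
\]
All estimates below are uniform in $k$. For $|s-\sigma_k|\le h$ we have $a=1+O(h)$, and for all $\alpha$ and $l$
\begin{equation}\label{eq:wkb}
|\partial^\alpha w_k|\le C_\alpha\lambda^{|\alpha|}|w_k|,\qquad |\partial^\alpha Lw_k|\le C_{\alpha,l}\lambda^{-l}|w_k| .
\end{equation}

On the layer $S_k=U\cap\{\sigma_k\le s\le\sigma_{k+1}\}$ write $\rho=(s-\sigma_k)/h\in[0,1]$ and $w_{k+1}=e^{g}w_k$, where
\[
g=i\lambda\bigl(\varphi(\cdot,\sigma_{k+1})-\varphi(\cdot,\sigma_k)\bigr)+\log a(\cdot,\sigma_{k+1},\lambda)-\log a(\cdot,\sigma_k,\lambda).
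\]
By \eqref{eq:envelope} and $\lambda h^3=1$,
\begin{equation}\label{eq:ratio}
\re g=2\lambda^{1/3}q(x,\sigma_k)\left(\rho-\tfrac12\right)+O(1).
\end{equation}
The real function $t=\im g+\beta\re g$ satisfies $\partial_xt=\lambda h(\nu(x,\sigma_k)+O(h))$, whence
\begin{equation}\label{eq:nonchar}
|p(x,\partial_xt)|\ge c(\lambda h)^m .
\end{equation}
Put $\omega=\max(|w_k|,|w_{k+1}|)$ on $S_k$. By \eqref{eq:ratio} the definitions on adjacent layers agree, and by \eqref{eq:envelope}
\begin{equation}\label{eq:weight}
e^{-\lambda\Phi(s)-C\lambda^{1/3}}\le\omega\le2e^{-\lambda\Phi(s)}.
\end{equation}

Call a $\lambda$-dependent smooth function $z$ \emph{negligible} if $|\partial^\alpha z|\le C_{\alpha,l}\lambda^{-l}\omega$ for all $\alpha$ and $l$. Call it \emph{tempered} if each of its derivatives is bounded by a power of $\lambda$. Negligible functions stay negligible under differentiation and under multiplication by tempered functions.

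Choose $\kappa\in\D((-\frac34,\frac34))$ with $0\le\kappa\le1$ and $\kappa=1$ on $[-\frac23,\frac23]$, and put
\[
v=\sum_k\kappa\left(\frac{s-\sigma_k}{h}\right)w_k .
\]
On $S_k$ only $w_k$ and $w_{k+1}$ occur. On the \emph{middle third} $\frac13\le\rho\le\frac23$ we have $v=w_k+w_{k+1}$. Elsewhere, by \eqref{eq:ratio}, the term which is being cut off is smaller than the other by a factor $e^{-c\lambda^{1/3}}$. Hence $|v|\ge\omega/2$ off the middle thirds, and $Lv$ is negligible by \eqref{eq:wkb}. Since $\Phi<0$ on $\supp f$, \eqref{eq:weight} shows that $f$ is negligible too. Thus $e=Lv-f$ is negligible.

\emph{Step 3: correction near the zeros.} On $S_k$ put $b=\cos(t/2)$. Let $\Lambda=i\pi+2\pi i\mathbb Z$. Then
\[
|b|\le C\min(1,\dist(g,\Lambda)),\qquad |1+e^g|\ge c\max(1,|e^g|)\min(1,\dist(g,\Lambda)).
\]
So if $\mu$ denotes the function equal to $|b|$ on the middle thirds and to $1$ elsewhere, then
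\begin{equation}\label{eq:lower}
|v|\ge c\,\omega\mu .
\end{equation}

Choose $\kappa_1\in\D((0,1))$ with $\kappa_1=1$ on $[\frac14,\frac34]$ and put $e_0=\kappa_1(\rho)e$. We construct negligible functions $z_j$ and $e_{j+1}$, supported where $\rho\in\supp\kappa_1$, such that
\begin{equation}\label{eq:recursion}
b^je_j=L(b^{j+m}z_j)+b^{j+1}e_{j+1},\qquad j=0,1,\dots
\end{equation}
By Leibniz' rule,
\[
L(b^{j+m}z)=\frac{(j+m)!}{j!}\,b^j\left(\tfrac i2\sin\tfrac t2\right)^mp(x,\partial_xt)\,z+b^{j+1}L_jz,
\]
where $L_j$ is a differential operator with tempered coefficients. Take
\[
z_j=\frac{j!}{(j+m)!}\,\frac{(-2i\sin\frac t2)^m}{p(x,\partial_xt)}\,e_j,
\]
which is negligible by \eqref{eq:nonchar}. The first term on the right then becomes $b^j(1-b^2)^me_j$. So \eqref{eq:recursion} holds with $e_{j+1}=b^{-1}(1-(1-b^2)^m)e_j-L_jz_j$.

Define $w=v-\sum_{j=0}^{n+1}b^{j+m}z_j$ on each layer. The correction vanishes near the ends of the layers, so $w\in\E(U)$. It is $b$ times a negligible function, so by \eqref{eq:wkb} and \eqref{eq:lower}, for large $\lambda$,
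\begin{equation}\label{eq:w}
|w|\ge c\,\omega\mu,\qquad|\partial^\alpha w|\le C_\alpha\lambda^{|\alpha|}\omega .
\end{equation}
Summing \eqref{eq:recursion} gives
\[
R:=Lw-f=(1-\kappa_1(\rho))e+b^{n+2}e_{n+2}.
\]

\emph{Step 4: the potential.} For $|\alpha|\le n$ and all $l$ we have $|\partial^\alpha R|\le C_l\lambda^{-l}\omega\mu^{n+2-|\alpha|}$. Where $\mu\ne0$, \eqref{eq:w} gives $|\partial^\alpha(1/w)|\le C\lambda^{|\alpha|}\omega^{-1}\mu^{-1-|\alpha|}$. Hence $r=-R/w$ satisfies
\[
|\partial^\alpha r|\le C\lambda^{-1}\mu^{n+1-|\alpha|},\qquad|\alpha|\le n .
\]
Extended by zero to $\{\mu=0\}$, the function $r$ therefore belongs to $C^n(U)$, and $\|r\|_{n,U}=O(\lambda^{-1})$. By construction $(L+r)w=f$. Finally $\Phi\ge\Phi(\delta')>0$ on $\{s>\delta'\}$, so \eqref{eq:weight} and \eqref{eq:w} show that $\|w\|_{n,U\cap\{s>\delta'\}}\to0$ as $\lambda\to\infty$.
\end{proof}

By duality we obtain uniqueness in one fixed geometric configuration.

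\begin{proposition}\label{prop:baire}
Let $P$ be an operator on $M$, and let $s$ and $U$ be as in Lemma \ref{lem:layers} for the principal symbol of $L=P^t$. Let $\theta\in\D(U)$ and $\delta\in\R$. For generic $V$ the following holds. If $u\in\D'(U)$, $(P+V)u=0$, and $s>\delta$ on $\supp u\cap\supp d\theta$, then $\theta u=0$ in $U\cap\{s<\delta\}$.
\end{proposition}

\begin{proof}
For $f\in\D(U\cap\{s<\delta\})$ and $n\in\N$, let $G(f,n)$ be the set of $V\in\E(M)$ for which some $w\in\E(U)$ satisfies
\begin{equation}\label{eq:G}
\|\theta((L+V)w-f)\|_{n,U}<\frac1n,\qquad\|[L,\theta]w\|_{n,U\cap\{s>\delta+1/n\}}<\frac1n .
\end{equation}
This set is open. To see that it is dense, let $V_0\in\E(M)$, $n'\ge n+m$ and $\epsilon>0$. Apply Lemma \ref{lem:layers} to $L+V_0$, with $n'$ in place of $n$ and $\delta'=\delta+1/n$. Multiply $r$ by a fixed function in $\D(U)$ equal to $1$ on $\supp\theta$. Keeping $w$ fixed, approximate the product in $C^{n'}$ by a function $r'\in\D(U)$. If $\epsilon$ is small and the approximation is close enough, then $V_0+r'\in G(f,n)$ and $\|r'\|_{n',M}\le C\epsilon$.

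Now let $V$ belong to $G(f,n)$ for all $n$ and all $f$ in a countable dense subset of $\D(U\cap\{s<\delta\})$. Given $u$, choose $\theta_1\in\D(U\cap\{s>\delta\})$ equal to $1$ near $\supp u\cap\supp d\theta$. For every $w\in\E(U)$ we have $\langle u,(L+V)(\theta w)\rangle=0$, and therefore
\[
\langle\theta u,f\rangle=-\langle u,\theta((L+V)w-f)\rangle-\langle u,\theta_1[L,\theta]w\rangle .
\]
Take $w$ as in \eqref{eq:G} and let $n\to\infty$. Since $u$ has finite order near $\supp\theta\cup\supp\theta_1$, we get $\langle\theta u,f\rangle=0$.
\end{proof}

We can now prove the main theorem of this section. The residual set in it is independent of the solution and of its domain.

\begin{theorem}\label{th:main}
Let $P$ be an operator with smooth coefficients on $M$. For generic $V\in\E(M)$ the following holds. If $\Omega\subset M$ is open, $u\in\D'(\Omega)$ and $(P+V)u=0$, then no exterior normal of $\supp u$ at a point $x\in\Omega$ is a non-hyperbolic direction for $P$ at $x$.
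\end{theorem}

\begin{proof}
Let $\mathcal S$ be the set of pairs $(x,c)\in M\times\R^d$ such that $x-c$ is a non-hyperbolic direction at $x$. Fix $(x_0,c_0)\in\mathcal S$ and put
\[
R=|x_0-c_0|,\qquad s(x)=\left|x-\tfrac12(x_0+c_0)\right|^2-\tfrac14R^2 .
\]
Then $s(x_0)=0$ and $ds(x_0)=x_0-c_0$. Choose $U\subset B(x_0,R)$ by Lemma \ref{lem:layers}, and $\theta\in\D(U)$ equal to $1$ near $x_0$. Outside $B(c_0,R)$ we have $s>0$ except at $x_0$. So there is $\delta>0$ with $s>\delta$ on $\supp d\theta\setminus B(c_0,R)$. For all $(x,c)$ in a neighborhood of $(x_0,c_0)$ it follows that $\theta=1$ near $x$ and
\begin{equation}\label{eq:config}
s(x)<\delta,\qquad U\subset B(x,2|x-c|),\qquad s>\delta\text{ on }\supp d\theta\setminus B(c,|x-c|).
\end{equation}
Countably many of these neighborhoods cover $\mathcal S$. Let $V$ lie in the intersection of the corresponding residual sets from Proposition \ref{prop:baire}.

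Suppose that a non-hyperbolic direction $N$ is an exterior normal of $\supp u$ at $x$. For small $t>0$ and $c=x+tN$ we have $(x,c)\in\mathcal S$, $B(x,2|x-c|)\subset\Omega$, and $u=0$ in $B(c,|x-c|)$. By \eqref{eq:config} and Proposition \ref{prop:baire}, $u$ vanishes near $x$. This contradicts $x\in\supp u$.
\end{proof}

A non-empty, relatively closed, proper subset of a connected open set has an exterior normal. Thus we obtain the following.

\begin{corollary}\label{cor:ucp}
Let $P$ be totally non-hyperbolic on $M$. For generic $V$, both $P+V$ and $P^t+V$ have the unique continuation property: a distributional zero solution on a connected open subset of $M$ which vanishes on a non-empty open set is zero.
\end{corollary}

We next show that, for most symbols, total non-hyperbolicity just means failure of hyperbolicity. A \emph{form} is a homogeneous polynomial. A form $p$ is \emph{hyperbolic} with respect to $N\in\R^d$ if $p(N)\ne0$ and $\tau\mapsto p(\xi+\tau N)$ has only real zeros for all $\xi\in\R^d$. It is \emph{strictly} hyperbolic if these zeros are simple for $\xi\notin\R N$. By G\aa rding's theorem \cite[Lemma 8.7.3]{H1}, the component $\Gamma$ of $N$ in $\{\xi\in\R^d\colon p(\xi)\ne0\}$ is then a convex cone, and $p$ is hyperbolic with respect to all its elements. We call $\Gamma$ a \emph{hyperbolicity cone}. Its dual
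\[
\Gamma^\circ=\{b\in\R^d\colon\langle b,N\rangle\ge0\text{ for all }N\in\Gamma\}
\]
is a \emph{propagation cone}.

\begin{definition}
A form $p$ of degree $m\ge2$ in $d\ge2$ variables is \emph{regular} if $\nabla p\neq0$ on $\C^d\setminus\{0\}$ and, in case $m=2$ or $d=4$, $p$ vanishes on no two-dimensional subspace of $\R^d$.
\end{definition}

If $m\ge3$ and $(m,d)\ne(3,4)$, all forms outside a proper algebraic subset are regular, since a general surface of degree at least four in projective three-space contains no line. Lorentzian quadratic forms are regular, and ultrahyperbolic ones are not. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:forms}
Let $p$ be a regular form. Every $N\in\R^d\setminus\{0\}$ is a non-hyperbolic direction or lies in the closure of a hyperbolicity cone. If $p$ is hyperbolic with respect to $N$, then $p/p(N)$ is real and strictly hyperbolic with respect to $N$.
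\end{lemma}

\begin{example}
(i) By Lemma \ref{lem:forms}, $P$ is totally non-hyperbolic if $p(x,\cdot)$ is regular and not hyperbolic for each $x$. An example is $D_1^4+\dots+D_{d-1}^4-D_d^4$.

(ii) For $d\ge2$, the operators $\partial_1\Delta$ and $\Delta\,(\partial_1^2-\partial_2^2-\dots-\partial_d^2)$ are totally non-hyperbolic. Indeed, for almost every $\xi$ the polynomial $|\xi|^2+2\tau\langle\xi,N\rangle+\tau^2|N|^2$ has two simple non-real zeros which are not zeros of the other factor.
\end{example}

\begin{remark}\label{rem:dense}
Suppose that $P$ has analytic coefficients, a real principal symbol, and a simple real characteristic. For each analytic $V$ there is then a local zero solution of $P+V$ supported on one side of a characteristic surface \cite[Theorem 5.2.1]{H0}. So the exceptional potentials in Corollary \ref{cor:ucp} are dense, and ``residual'' cannot be replaced by ``open and dense''.
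\end{remark}

\section{A characterization of surjectivity for generic potentials}\label{sec:surj}

We say that $P$ is \emph{of principal type in $M$} if $p$ satisfies the Nirenberg--Tr\`eves condition (P) and the non-trapping condition of \cite[Theorem 26.11.1]{H4} on every compact subset of $M$. This depends only on $p$ and passes to the transpose. It holds if $p$ is real and no complete bicharacteristic stays over a compact subset of $M$. It also holds if $p$ has constant coefficients and $\nabla p\ne0$ on $\R^d\setminus\{0\}$. We use it only through semi-global solvability \cite[Theorems 26.1.7 and 26.11.2]{H4}:

\begin{enumerate}
\item[(S)] Let $Q$ be of principal type in $M$, with $Q^t$ injective on $\E'(M)$, and let $K\subset M$ be compact. For $g\in\E(M)$, respectively $g\in\E'(M)$, there is $u\in\E(M)$, respectively $u\in\D'(M)$, with $Qu=g$ near $K$.
\end{enumerate}

An open set $X\subset M$ is \emph{$Q$-convex for supports} if for every compact $K\subset X$ there is a compact $K'\subset X$ such that $v\in\E'(X)$ and $\supp Q^tv\subset K$ imply $\supp v\subset K'$. The next lemma is standard (cf.\ \cite{Mal,DH}).

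\begin{lemma}\label{lem:fa}
Let $Q$ be an operator on $M$ and let $X\subset M$ be open.
\begin{enumerate}[\upshape(i)]
\item If $Q$ is as in {\upshape(S)} and $X$ is $Q$-convex for supports, then $Q$ is surjective on $\E(X)$.
\item If $Q$ is surjective on $\E(X)$, and $v_j\in L^2\cap\E'(X)$ are such that all $Q^tv_j$ are supported in one compact subset of $X$, then the same is true of the $v_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $Q^tv_i$ be an equicontinuous net in $\E'(X)$ converging weakly to $\mu$. The $v_i$ are supported in one compact set $K'\subset X$. Given $g\in\E(X)$, choose $u\in\E(X)$ with $Qu=g$ near $K'$. Then $\langle v_i,g\rangle=\langle Q^tv_i,u\rangle$ is bounded and convergent. By the Banach--Steinhaus theorem the limit defines $v\in\E'(X)$, and $Q^tv=\mu$. By the Krein--\v Smulian theorem $Q^t$ has weakly closed range. As $Q^t$ is injective, $Q$ is surjective.

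(ii) Multiplying by non-zero constants, we may assume that $(v_j)$ is bounded in $L^2$. Then $\langle v_j,Qu\rangle=\langle Q^tv_j,u\rangle$ is bounded for each $u\in\E(X)$. So $(v_j)$ is weakly bounded in $\E'(X)$, hence equicontinuous.
\end{proof}

\begin{theorem}\label{th:every}
Let $P$ be totally non-hyperbolic and of principal type in $M$. For generic $V$, the operator $P+V$ is surjective on $\E(X)$ for every open set $X\subset M$.
\end{theorem}

\begin{proof}
Let $Q=P+V$ with $V$ as in Corollary \ref{cor:ucp}. For $v\in\E'(M)$, unique continuation shows that
\begin{equation}\label{eq:open}
\supp v\setminus\supp Q^tv\text{ is open.}
\end{equation}
So the boundary of $\supp v$ lies in $\supp Q^tv$. In particular $Q^t$ is injective. If $v\in\E'(X)$, the maximum of $|x|$ and the minimum of $\dist(x,X^c)$ on $\supp v$ are attained on $\supp Q^tv$. Hence $X$ is $Q$-convex for supports, and Lemma \ref{lem:fa} applies.
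\end{proof}

We turn to hyperbolic principal parts. Put $d_X(x)=\dist(x,X^c)$. We say that $d_X$ satisfies the \emph{minimum principle} in a locally closed set $S$ if
\[
\min_Kd_X=\min_{\partial_SK}d_X
\]
for every non-empty compact $K\subset S\cap X$. Here $\partial_SK$ is the boundary relative to $S$, and $\min_\emptyset=\infty$.

In the next two propositions, $p$ is a real, regular, hyperbolic form, and $Q$ is an operator on $\R^d$ with principal part $p(D)$. Let $\Gamma$ be a hyperbolicity cone and $N\in\partial\Gamma\setminus\{0\}$. Since $\Gamma$ is convex and $\nabla p(N)\neq0$, we have:
\begin{enumerate}[(a)]
\item near $N$ the real zero set of $p$ coincides with $\partial\Gamma$, and one of the vectors $\pm\nabla p(N)$ lies in $\Gamma^\circ$;
\item every $b\in\Gamma^\circ$ orthogonal to $N$ is a multiple of $\nabla p(N)$.
\end{enumerate}
Moreover, every $b\in\partial\Gamma^\circ\setminus\{0\}$ is orthogonal to some such $N$.

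By Lemma \ref{lem:forms}, $Q^t$ is strictly hyperbolic with respect to every element of $\Gamma$. We use two consequences \cite[Section 23.2]{H3}. First, no element of $\Gamma$ is an exterior normal of the support of a zero solution. Second, if $f\in L^2$ is supported in a closed ball $B$, then $Q^tu=f$ has a solution $u\in L^2_{\rm loc}$ supported in $B+\Gamma^\circ$.

\begin{proposition}\label{prop:nec}
If $Q$ is surjective on $\E(X)$, then $d_X$ satisfies the minimum principle in $(y+\Gamma^\circ)\setminus\{y\}$ for every $y\in\R^d$ and every hyperbolicity cone $\Gamma$.
\end{proposition}

\begin{proof}
We first show that, if $x-y\in\partial\Gamma^\circ\setminus\{0\}$ and $\rho>0$, there is $u\in L^2_{\rm loc}$ with
\begin{equation}\label{eq:retarded}
\supp Q^tu\subset\overline{B(y,\rho)},\qquad x\in\supp u\subset\overline{B(y,\rho)}+\Gamma^\circ .
\end{equation}
By (b), $t\mapsto(y+t(x-y),N)$ is a bicharacteristic for some $N\in\partial\Gamma\setminus\{0\}$. By \cite[Theorem 26.1.5]{H4} there is $u_0\in H^m_{\rm loc}$ whose wave front set is generated by the arc $0\le t\le2$, while that of $Q^tu_0$ is generated by the endpoints. Let $\chi_0\in\D(B(y,\rho))$ be $1$ near $y$, and solve $Q^tu=\chi_0Q^tu_0$ as above. The part $t<2$ of the bicharacteristic does not meet $WF(Q^t(u-u_0))$, and for very negative $t$ it does not meet $WF(u-u_0)$. By propagation of singularities \cite[Theorem 26.1.1]{H4}, $(x,N)\notin WF(u-u_0)$. Hence $(x,N)\in WF(u)$, which proves \eqref{eq:retarded}.

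Suppose that the minimum principle fails for a compact subset $K$ of $S\cap X$, where $S=(y+\Gamma^\circ)\setminus\{y\}$. Let $\epsilon=\min_Kd_X$ and $C=\{x\in K\colon d_X(x)=\epsilon\}$. Then $C$ lies in the interior of $K$ relative to $S$. Choose $\chi\in\D(\R^d\setminus\{y\})$ with $\chi=1$ near $C$ and $S\cap\supp\chi\subset K$. On the compact set $K_0=S\cap\supp d\chi$ we have $d_X>\epsilon$. So $K_0+\overline{B(0,\epsilon)}$ has a compact neighborhood $K_1$ in $X$.

Take $x\in C$ and $z\in X^c$ with $|x-z|=\epsilon$. The point $x$ is on the boundary of $y+\Gamma^\circ$, since $d_X$ decreases in the direction of $z$. Put $a_j=(1-1/j)(z-x)$, so that $K+a_j\subset X$. Let $u_j$ be as in \eqref{eq:retarded} for the points $x+a_j$, $y+a_j$ and a radius $\rho_j$, and put $v_j=\chi(\cdot-a_j)u_j$. If $\rho_j$ is small enough, then
\[
v_j\in L^2\cap\E'(X),\qquad\supp Q^tv_j\subset K_1,\qquad x+a_j\in\supp v_j .
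\]
Since $x+a_j\to z\notin X$, this contradicts Lemma \ref{lem:fa} (ii).
\end{proof}

For the converse we use two facts about the exterior normals of a relatively closed set $F$ in an open set \cite[Theorems 8.5.9 and 8.5.11]{H1}. If $p$ vanishes on all of them and $N$ is one at $x$, then $x+t\nabla p(N)\in F$ for small $|t|$. If $\langle b,\nu\rangle\le0$ for all exterior normals $\nu$, then $F$ is invariant under the forward flow of the constant vector field $b$.

\begin{proposition}\label{prop:suff}
Assume that $d_X$ satisfies the minimum principle in $(y+\Gamma^\circ)\setminus\{y\}$ for all $y$ and all hyperbolicity cones $\Gamma$. Let $K\subset F\subset X$ be compact sets such that every exterior normal of $F$ at a point outside $K$ lies on the boundary of a hyperbolicity cone. Then $\dist(F,X^c)=\dist(K,X^c)$.
\end{proposition}

\begin{proof}
Suppose that $\epsilon=\dist(F,X^c)<\dist(K,X^c)$. Choose $x_0\in F$ and $z_0\in X^c$ at distance $\epsilon$, and put $N=(x_0-z_0)/\epsilon$. Then $-N$ is an exterior normal of $F$ at $x_0$. The negative of a hyperbolicity cone is again one, so $N\in\partial\Gamma$ for some $\Gamma$. Let $b=\pm\nabla p(N)\in\Gamma^\circ$ and
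\[
x_t=x_0+tb,\qquad z_t=z_0+tb,\qquad y_t=\tfrac12(x_t+z_t).
\]
Let $[\alpha,\beta]$ be the component of $0$ in the compact set $J=\{t\colon x_t\in F,\ z_t\in X^c\}$. For $t\in J$ we have $x_t\notin K$, and $-N$ is an exterior normal of $F$ at $x_t$. Hence $x_t\in F$ for all $t$ in an open interval $I\supset[\alpha,\beta]$.

Put $G=F+\overline{B(0,\epsilon/2)}$. Then $d_X\ge\epsilon/2$ on $G$, with strict inequality in the interior of $G$. For $t\in I$ we have $y_t\in G$ and $B(x_t,\epsilon)\subset X$. It follows that
\begin{equation}\label{eq:ray}
d_X(y_t)=\epsilon/2\iff t\in J\qquad(t\in I).
\end{equation}

If $\nu$ is a unit exterior normal of $G$ at $y$, then $x=y-\epsilon\nu/2$ lies in $F$, and $\nu$ is an exterior normal of $F$ at $x$. For $t\in[\alpha,\beta]$ the set $F$ misses $B(z_t,\epsilon)$, so $x_t$ is the only point of $F$ in $\overline{B(y_t,\epsilon/2)}$. Thus $y\to y_t$ forces $x\to x_t$ and $\nu\to-N$. By (a) and compactness, the segment $\{y_t\colon\alpha\le t\le\beta\}$ has a convex open neighborhood $T$ in which all exterior normals of $G$ lie in $-\partial\Gamma$. Therefore
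\begin{equation}\label{eq:future}
(y+\Gamma^\circ)\cap T\subset G\qquad\text{for }y\in G\cap T .
\end{equation}

Since $[\alpha,\beta]$ is a component of $J$, there are $\alpha'<\alpha''<\alpha$ and $\beta'>\beta$ in $I$ with $y_{\alpha'},y_{\beta'}\in T$ and $\alpha'',\beta'\notin J$. Put $S=(y_{\alpha''}+\Gamma^\circ)\setminus\{y_{\alpha''}\}$. If $b'\in\Gamma^\circ$ is not a multiple of $b$, then by (b) the vectors $b$ and $b'$ are not orthogonal to a common element of $\partial\Gamma\setminus\{0\}$. So $(\alpha''-\alpha')b+b'$ is an interior point of $\Gamma^\circ$. By \eqref{eq:future} with $y=y_{\alpha'}$, the points of $S\cap T$ off the line $\{y_t\colon t\in\R\}$ are interior to $G$, and $d_X>\epsilon/2$ at these points.

The set $C=\{y_t\colon t\in J\cap[\alpha'',\beta']\}$ is a non-empty compact subset of $S\cap T$, and it contains neither $y_{\alpha''}$ nor $y_{\beta'}$. By \eqref{eq:ray} and the preceding paragraph, $C$ has a compact neighborhood in $S$ on which $d_X\ge\epsilon/2$, with equality exactly on $C$. This violates the minimum principle in $S$.
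\end{proof}

Combining these results, we obtain the main theorem of this section.

\begin{theorem}\label{th:char}
Let $p$ be a regular form, and let $P$ be an operator with smooth coefficients on $\R^d$ and principal part $p(D)$. There is a residual set $\mathcal G\subset\E(\R^d)$ such that, for every open set $X\subset\R^d$, the following are equivalent.
\begin{enumerate}[\upshape(i)]
\item Some operator with smooth coefficients on $\R^d$ and principal part $p(D)$ is surjective on $\E(X)$.
\item $P+V$ is surjective on $\E(X)$ for every $V\in\mathcal G$.
\item $d_X$ satisfies the minimum principle in $(y+\Gamma^\circ)\setminus\{y\}$ for every $y\in\R^d$ and every propagation cone $\Gamma^\circ$ of $p$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $p$ is not hyperbolic, then (iii) is void, and (i) and (ii) hold by Lemma \ref{lem:forms} and Theorem \ref{th:every}. So let $p$ be hyperbolic. After multiplication by a constant it is real. Let $\mathcal G$ be given by Theorem \ref{th:main} for $P^t$. Clearly (ii) implies (i), and (i) implies (iii) by Proposition \ref{prop:nec}.

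Assume (iii), and let $Q=P+V$ with $V\in\mathcal G$. For $v\in\E'(\R^d)$ put $F=\supp v$ and $K=\supp Q^tv$. By Theorem \ref{th:main} and Lemma \ref{lem:forms}, each exterior normal of $F$ outside $K$ lies in the closure of a hyperbolicity cone. By uniqueness for strictly hyperbolic operators it lies on the boundary. In particular, a linear function with non-characteristic gradient attains its maximum over $F$ only on $K$. Such gradients are dense, so $F$ lies in the convex hull of $K$, and $Q^t$ is injective. If $v\in\E'(X)$, then $\dist(F,X^c)=\dist(K,X^c)$ by Proposition \ref{prop:suff}. Hence $X$ is $Q$-convex for supports, and (ii) follows from Lemma \ref{lem:fa} (i).
\end{proof}

If $p$ is hyperbolic, then $X=\R^d\setminus\{0\}$ violates (iii). This gives a counterpart of \cite[Corollary 10.8.2]{H2} in which ``elliptic'' is replaced by ``not hyperbolic''.

\begin{corollary}
For a regular form $p$ the following are equivalent.
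\begin{enumerate}[\upshape(i)]
\item $p$ is not hyperbolic.
\item For some $V\in\E(\R^d)$, $p(D)+V$ is surjective on $\E(X)$ for all open $X\subset\R^d$.
\item For generic $V\in\E(\R^d)$, $p(D)+V$ is surjective on $\E(X)$ for all open $X\subset\R^d$.
\end{enumerate}
\end{corollary}

\section{Runge pairs for totally non-hyperbolic operators}\label{sec:runge}

For a relatively closed set $F\subset M$, let $\E(F)$ be the quotient of $\E(M)$ by the functions which are flat on $F$. By Whitney's extension theorem this is the space of smooth Whitney jets on $F$. Its dual $\E'(F)$ consists of the distributions with compact support in $F$. Let $A_1\subset A_2$ be subsets of $M$, both open or both relatively closed. They form a \emph{$Q$-Runge pair} if restriction maps the kernel of $Q$ in $\E(A_2)$ onto a dense subspace of its kernel in $\E(A_1)$.

The following theorem is the Lax--Malgrange theorem, together with its analogue for Whitney jets, without ellipticity.

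\begin{theorem}\label{th:runge}
Let $P$ be totally non-hyperbolic and of principal type in $M$. For generic $V$, the operator $Q=P+V$ has the following properties.
\begin{enumerate}[\upshape(i)]
\item Open sets $X_1\subset X_2\subset M$ form a $Q$-Runge pair if and only if $X_2\setminus X_1$ has no compact connected component.
\item Relatively closed sets $F_1\subset F_2\subset M$ form a $Q$-Runge pair if and only if $F_2$ contains no connected component of $M\setminus F_1$ which is relatively compact in $M$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $V$ be as in Corollary \ref{cor:ucp}. Then $Q$ and $Q^t$ are injective on $\E'(M)$. By the proof of Theorem \ref{th:every}, $Q$ is surjective on $\E(A)$ for every open $A\subset M$. Passing to quotients, the same holds for closed $A$. So the annihilator of the kernel of $Q$ in $\E(A)$ is $Q^t\E'(A)$. By the Hahn--Banach theorem and the injectivity of $Q^t$, the sets $A_1\subset A_2$ form a Runge pair if and only if
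\begin{equation}\label{eq:runge}
v\in\E'(A_2),\ \supp Q^tv\subset A_1\ \Longrightarrow\ \supp v\subset A_1 .
\end{equation}

Suppose that $v$ violates \eqref{eq:runge}. In case (i), $\supp v\setminus X_1$ is non-empty and compact, and it is open in $X_2\setminus X_1$ by \eqref{eq:open}. So it contains a compact component of $X_2\setminus X_1$. In case (ii), \eqref{eq:open} shows that $\supp v$ contains a component of $M\setminus F_1$. This component is relatively compact and lies in $F_2$. Hence the topological conditions are sufficient.

For their necessity, let $C\subset M$ be non-empty and compact. Choose a ball $B\Subset M$ centered at a boundary point of $C$, and a point $y\in B\setminus C$. By (S) for $Q^t$, there is a distribution $u$ with $Q^tu=\delta_y$ near $C\cup\overline B$. Since $p(y,\cdot)\ne0$, the operator $Q^t$ raises the order of a non-zero distribution supported at $y$ by $m$. So $u$ does not vanish in $B\setminus\{y\}$. Total non-hyperbolicity forces $d\ge2$, so this set is connected, and $B\subset\supp u$ by unique continuation.

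If $X_2\setminus X_1$ has a compact component, then, being locally compact, it has a non-empty compact open subset $C$. Take $u$ as above, and $\chi\in\D(X_2)$ equal to $1$ near $C$. If $\chi$ is supported close enough to $C$, then $v=\chi u$ violates \eqref{eq:runge}.

Finally, let $G\subset F_2$ be a relatively compact component of $M\setminus F_1$, and take $u$ for $C=\overline G$. Near $C$ write $u=\sum_\alpha\partial^\alpha u_\alpha$, a finite sum with continuous $u_\alpha$, and put $v=\sum_\alpha\partial^\alpha(\mathbf 1_Gu_\alpha)$. Then $\supp v\subset\overline G\subset F_2$ and $v=u$ in $G$. So $\supp Q^tv\subset\partial G\subset F_1$, while $\supp v$ contains the non-empty set $B\cap G$. Again \eqref{eq:runge} fails.
\end{proof}

\appendix
\section{Hyperbolic directions of regular forms}

\begin{proof}[Proof of Lemma \ref{lem:forms}]
We begin with an observation. Let $p$ be real with $\nabla p\ne0$ off the origin, and assume that
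\begin{equation}\label{eq:real}
\text{for each }\xi\in\R^d,\ \tau\mapsto p(\xi+\tau N)\text{ is zero or has only real zeros.}
\end{equation}
Let $\ell$ be a real projective line through $N$ on which $p$ does not vanish identically. We claim that the zeros of $p$ on $\ell$ other than $N$ are simple, and that $p|_\ell$ vanishes at most to second order at $N$.

Indeed, let $f(\tau,\epsilon)$ be a real polynomial such that $f(\cdot,0)$ has a multiple real zero at which $\partial_\epsilon f\ne0$. Then $f(\cdot,\epsilon)$ has non-real zeros for small $\epsilon$ of a suitable sign. Apply this to $p(\xi+\epsilon e+\tau N)$, and, when $p(N)=0$, to $\tau^{-1}p(N+\tau(\xi+\epsilon e))$. In each case choose $e$ not orthogonal to $\nabla p$ at the zero in question. This proves the claim.

If $p$ is hyperbolic with respect to $N$, then $p(\xi)/p(N)$ is, up to sign, a product of real roots. So the second assertion of the lemma follows from the claim.

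For the first assertion, suppose that $N$ is not a non-hyperbolic direction. If $d=2$, then $p$ is a product of pairwise non-proportional linear forms. A factor not proportional to a real form would give a simple non-real zero. So $p$ is hyperbolic with respect to every non-characteristic vector, and these vectors are dense.

Let $d\ge3$. Then $p$ is irreducible, because two factors would have a common complex zero at which $\nabla p=0$. The degree of $p(\xi+\tau N)$ in $\tau$ is at least $m-1\ge1$ for generic $\xi$, since $\nabla p(N)\neq0$. By irreducibility, its zeros are simple for all $\xi$ in a dense open subset of $\R^d$. They are therefore real, and \eqref{eq:real} follows from Hurwitz's theorem. The conjugate form $\bar p$ vanishes at these zeros as well, so $p$ divides $\bar p$. Thus we may assume that $p$ is real. If $p(N)\neq0$, we are done. So let $p(N)=0$.

Let $T=\nabla p(N)^\perp\subset\R^d$, and for $\xi\in T$ let $q(\xi)$ be the coefficient of $\sigma^2$ in $p(N+\sigma\xi)$. This is a quadratic form on $T/\R N$. By the claim, $q(\xi)=0$ implies that $p$ vanishes on $\operatorname{span}\{N,\xi\}$. As $p$ is irreducible, $q\ne0$.

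We show that $q$ is semi-definite. Otherwise $d\ge4$, and $p$ vanishes on a real plane. By regularity, $d\ge5$ and $m\ge3$. The real zeros of an indefinite quadratic form are Zariski dense in its complex zeros, and such a form is square-free. So $q$ divides $p|_T$. Extending $q$ to $\R^d$, we get
\[
p=\langle\nabla p(N),\cdot\rangle\,p_1+q\,p_2
\]
with forms $p_1$, $p_2$ of positive degree (or zero). Since $d\ge5$, the four factors have a common zero in $\C^d\setminus\{0\}$. There $\nabla p=0$, a contradiction.

Replacing $p$ by $-p$ if necessary, we have $q\ge0$. Choose $e\in\R^d$ with $\langle\nabla p(N),e\rangle<0$, and $\epsilon_0>0$ with $p(N+\epsilon e)<0$ for $0<\epsilon\le\epsilon_0$. Fix $\xi\in T$ with $q(\xi)>0$, and put $E=\operatorname{span}\{N,e,\xi\}$. In the projective plane of $E$, every real line through $N$ meets $\{p=0\}$ in $m$ real points. All of them are simple, except for the double point $N$ on the tangent line spanned by $N$ and $\xi$.

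Suppose that $\epsilon_j\downarrow0$, and that real lines $\ell_j$ through $N+\epsilon_je$ in this plane contain non-real zeros of $p$. Along a subsequence, $\ell_j$ converges to a line through $N$, and a conjugate pair of zeros converges to a multiple zero. So the limit line is the tangent line, and for large $j$ this pair consists of the only zeros on $\ell_j$ near $N$. But $p(N+\epsilon_je)<0$, while $p>0$ near $N+\sigma\xi$ for fixed small $\sigma\ne0$. Hence $\ell_j$ also contains a real zero near $N$, a contradiction.

Thus $p|_E$ is hyperbolic with respect to $N+\epsilon e$ for small $\epsilon>0$. By G\aa rding's theorem the same holds for all $0<\epsilon\le\epsilon_0$. The union of the spaces $E$ is dense in $\R^d$. By Hurwitz's theorem, $p$ is hyperbolic with respect to $N+\epsilon e$ for $0<\epsilon\le\epsilon_0$. So $N$ lies in the closure of a hyperbolicity cone.
\end{proof}

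\end{document}
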